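# Essential self-adjointness of the two-electron Dirac–Coulomb Hamiltonian

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unprojected Hamiltonian of two Dirac particles with Coulomb interaction, in the field of any number of point nuclei, is essentially self-adjoint when each coupling constant is below an absolute constant. This answers, at small coupling, the self-adjointness question for relativistic helium posed by Dereziński and Jeziorski. For extended nuclei of arbitrary charge we find the exact threshold for the pair coupling, which is $\sqrt3$.

## 1. Introduction

On $L^2(\mathbb R^6;\mathbb C^4\otimes\mathbb C^4)$ consider
$$
H=\sum_{j=1}^2\Big(\alpha_j\cdot p_j+m_j\beta_j-\sum_{n=1}^N\frac{\nu_n}{|x_j-z_n|}\Big)+\frac{\kappa}{|x_1-x_2|}.
$$
Here $p_j=-i\nabla_{x_j}$, the Dirac matrices $\alpha_j=(\alpha_j^1,\alpha_j^2,\alpha_j^3)$ and $\beta_j$ act on the $j$-th factor, the points $z_n$ are distinct, and all parameters are real. For electrons, $\kappa=\alpha_{\rm fs}$ is the fine structure constant and $\nu_n=Z_n\alpha_{\rm fs}$.

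We define $H$ on smooth functions with compact support away from the singularities. By Hardy's inequality, and because the singular set has codimension three, the domains $C_c^\infty(\mathbb R^6)$ and $H^1(\mathbb R^6)$ give the same closure. Thus $u\in D(H^*)$ exactly when $u$ and the distribution $Hu$ lie in $L^2$.

### Previous results

The theory for one particle is highly developed. Kato [8] proved essential self-adjointness for $|\nu|<1/2$, and the sharp range is $|\nu|\le\sqrt3/2$. Cassano and Pizzichillo [2] classified all self-adjoint realizations for spherically symmetric Coulomb-type potentials. General charge distributions are treated in [7] and [1].

For two particles the question was raised by Dereziński [6], following Jeziorski. Okaji, Kalf and Yamada [10] stated essential self-adjointness on antisymmetric functions for $|\nu|<\sqrt3/2$ and all $\kappa\ne0$, but Deckert and Oelker [5] found a gap in the proof.

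To our knowledge the best established result is that of [5]; see also [9]. For a *bounded* external potential and $|\kappa|<2/\pi$, it constructs a self-adjoint extension distinguished by finite potential energy. It does not cover point nuclei and does not assert essential self-adjointness.

### New results

**Theorem 1.** *There is an absolute constant $\varepsilon_0>0$ such that $H$ is essentially self-adjoint whenever $|\kappa|\le\varepsilon_0$ and $\max_n|\nu_n|\le\varepsilon_0$.*

**Theorem 2.** *If there are no point nuclei and $|\kappa|\le\sqrt3$, then $H+B$ is essentially self-adjoint for every bounded symmetric $B$. If $|\kappa|>\sqrt3$, then $H$ is not essentially self-adjoint, whatever the $\nu_n$. For $m_1=m_2$ this failure occurs in the antisymmetric subspace.*

For identical particles the positive statements pass to the antisymmetric subspace, since the antisymmetrizer commutes with the operator and preserves its domain. Hence every two-electron atom or molecule has a unique Dirac–Coulomb dynamics when $\alpha_{\rm fs}\max(1,Z_1,\dots,Z_N)\le\varepsilon_0$. Theorem 2 also shows that the statement in [10] cannot hold for all $\kappa$.

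We do not compute $\varepsilon_0$. The physical value of $\alpha_{\rm fs}$ is therefore covered for extended nuclei, by Theorem 2, but is not certified for point nuclei. We do not treat the full range $|\nu_n|\le\sqrt3/2$, or three or more electrons.

### The method

The massless kinetic energy has eigenvalues $\pm|p_1|\pm|p_2|$. It is not elliptic, and the interaction is not relatively bounded by it [5]. Two particles with large opposite momenta and opposite energies travel together, so their interaction matters however small $\kappa$ is. The main task is to show that nothing is lost when both particles reach a nucleus.

We decompose dyadically in the *total* momentum, which commutes with the interaction. This reduces Theorem 1 to a weighted resolvent estimate (Section 4). We prove that estimate by positive commutators of Morawetz type. Separated particles are controlled by a half-space argument that uses no information about the collision region (Section 5). In the collision region, dilation identities control the interaction energy through its sign (Section 6).

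## 2. The pair operator: proof of Theorem 2

Bounded symmetric terms do not affect essential self-adjointness, so we set $m_j=0$ and $B=0$. Put
$$
X=\tfrac12(x_1+x_2),\quad x=x_1-x_2,\quad r=|x|,\quad P=p_1+p_2,\quad p=\tfrac12(p_1-p_2).
$$
Superscripts on vectors denote components. Define
$$
T=\alpha_1\cdot p_1+\alpha_2\cdot p_2=T_x+T_X,\qquad T_x=(\alpha_1-\alpha_2)\cdot p,\qquad T_X=\tfrac12(\alpha_1+\alpha_2)\cdot P,
$$
$$
V=\kappa/r,\qquad H_x=T_x+V.
$$

We first show that $H_x$ is essentially self-adjoint on $C_c^\infty(\mathbb R^3\setminus0)$ for $|\kappa|\le\sqrt3$, using the classical separation of variables. The case $\kappa=0$ is clear, so let $\kappa\neq0$.

Use the representation $\alpha=\sigma\oplus(-\sigma)$ and split $\mathbb C^2\otimes\mathbb C^2=\mathbb C\oplus\mathbb C^3$ into singlet and triplet. Up to signs, which $x\mapsto-x$ removes, $T_x$ is a direct sum of the operators
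$$
\text{(I)}\quad(\xi,\Xi)\mapsto2(-\operatorname{div}\Xi,\nabla\xi),\qquad\qquad \text{(II)}\quad(\xi,\Xi)\mapsto(0,2\operatorname{curl}\Xi).
$$
Let $(\xi,\Xi)\in L^2$ solve $(T_x+U)(\xi,\Xi)=0$, where $U=\kappa/r\pm i$. For a spherical harmonic $\mathcal Y$ of degree $\ell$, set
$$
\lambda=\sqrt{\ell(\ell+1)},\qquad e_R=\hat x\mathcal Y,\qquad e_P=\lambda^{-1}\nabla_{\mathbb S^2}\mathcal Y,\qquad e_T=\hat x\times e_P,
$$
where $\hat x=x/r$. The last two fields are absent when $\ell=0$.

Components on which $T_x$ acts as zero vanish, because $U\ne0$. The remaining components have the form

- $\xi=a\mathcal Y/r$ and $\Xi=(be_R+ce_P)/r$ in case (I), with $\ell\ge0$;
- $\Xi=(ae_T-be_P-ce_R)/r$ in case (II), with $\ell\ge1$.

Here $a,b,c\in L^2(0,\infty)$. With $\epsilon=1$ in (I) and $\epsilon=0$ in (II), the equations are
$$
a'=\frac{\epsilon a}{r}-\frac{Ub}2,\qquad b'=-\frac{\epsilon b}{r}+\frac{\lambda c}{r}+\frac{Ua}2,\qquad c=-\frac{2\lambda a}{rU}.\tag{1}
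$$
They imply
$$
(\operatorname{Im}\bar ab)'=\tfrac12\operatorname{Im}U\,(|a|^2+|b|^2+|c|^2).\tag{2}
$$
The system for $(a,b)$ has a regular singular point at $0$, with exponents $\pm\gamma$ given by
$$
\gamma^2=\epsilon^2+\lambda^2-\kappa^2/4\ge1-\kappa^2/4.
$$
If $\kappa^2\le3$ then $\gamma\ge1/2$, so a square integrable solution is $O(r^\gamma)$. The function $\operatorname{Im}\bar ab$ is then monotone and integrable, and it vanishes at $0$. It is therefore zero, and (2) gives $a=b=c=0$. So $H_x$ is essentially self-adjoint.

Now let $u\in L^2(\mathbb R^6)$ solve $(T+V\pm i)u=0$, and let $\psi\in C_c^\infty(\mathbb R^3)$. Then $\psi(P)u$ solves the same equation and lies in the domains of the self-adjoint operators $T_X$ and $H_x$. Pairing with $\psi(P)u$ and taking imaginary parts gives $\psi(P)u=0$. Hence $u=0$.

Conversely, let $\kappa^2>3$. Consider (1) in case (I) with $\ell=0$ and $U=\kappa/r$. All solutions are square integrable near $0$, and by (2) one of them has $\operatorname{Im}\bar ab\equiv1$. Cut it off to small $r$ and multiply by a test function of $X$, so that the support avoids the nuclei. The resulting $u$ lies in $D(H^*)$. Integration by parts shows that $\operatorname{Im}\langle u,H^*u\rangle$ is a nonzero multiple of $\lim_{r\to0}\operatorname{Im}\bar ab$. Thus $H^*$ is not symmetric.

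In case (I) the two particles have the same chirality. The singlet part of $u$ is even in $x$ and the triplet part is odd, so $u$ is antisymmetric. ∎

## 3. Tools

Conjugation by $\beta_1\beta_2$ changes the sign of $T$. In proving Theorem 1 we may therefore assume $0\le\kappa\le1$. Inner products are antilinear in the first argument, and $\langle y\rangle=(1+|y|^2)^{1/2}$.

### Norms

Put
$$
\|a\|_s=\|\langle p\rangle^sa\|,\qquad \|a\|_{\mathcal W}^2=\|a\|_{-1/2}^2+\|T_xa\|_{-1/2}^2,\qquad \|a\|_{\mathcal V}^2=\|a\|_{\mathcal W}^2+\|V^{1/2}a\|^2 .
$$
Multiplication by a smooth function of $x$ that is bounded with all its derivatives is bounded on $\mathcal W$. The eigenvalues of the symbol of $T_x$ are $0,\pm2|p|$, so $|T_x|\lesssim\langle p\rangle^{-1}(1+T_x^2)$. This and Kato's inequality $r^{-1}\le\frac\pi2|p|$ give
$$
|\langle a,T_xb\rangle|\lesssim\|a\|_{\mathcal W}\|b\|_{\mathcal W},\qquad |\langle a,H_xb\rangle|\lesssim\|a\|_{\mathcal V}\|b\|_{\mathcal V},\qquad \|Va\|_{-1/2}\lesssim\sqrt\kappa\,\|V^{1/2}a\|.\tag{3}
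$$

### Multiplier identities

Let
$$
K=\alpha_1\cdot p_1-\alpha_2\cdot p_2=(\alpha_1+\alpha_2)\cdot p+\tfrac12(\alpha_1-\alpha_2)\cdot P.
$$
Then $KT=TK=|p_1|^2-|p_2|^2=2P\cdot p$. For a symmetric scalar operator $Y$ and a real function $U$,
$$
2\operatorname{Im}\langle KYa,Ta\rangle=\langle a,i[2P\cdot p,Y]a\rangle,\tag{4}
$$
$$
2i\operatorname{Im}\langle KYa,Ua\rangle=\big\langle a,\big(Y[K,U]+[Y,U]K-U[K,Y]\big)a\big\rangle.\tag{5}
$$

### Symbol calculus

For an order function $m$ on phase space, let $S(m)$ be the class of symbols whose derivatives of every order $\ge0$ are $O(m)$. Let $\Psi(m)$ be the corresponding class of operators. We use three standard facts [13, Ch. 4]:

- $\Psi(m)\Psi(m')\subset\Psi(mm')$.
- Operators in $\Psi(1)$ are bounded on $L^2$.
- If $U$ is a scalar function of position with $\nabla U\in S(m)$, and the momentum gradient of the symbol of $Y$ lies in $S(m')$, then $[Y,U]\in\Psi(mm')$.

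The *$P$-spectrum* of a function is the support, in $P$, of its Fourier transform in $X$. In Sections 5 and 6 we apply the calculus to functions whose $P$-spectrum lies in a fixed compact set avoiding $0$. We may thus compose on the right with a cutoff in $P$ and ignore powers of $\langle P\rangle$. With this convention,
$$
T_X\in\Psi(1),\qquad K\in\Psi(\langle p\rangle),\qquad [T_x,K]=-[T_X,K]\in\Psi(\langle p\rangle).\tag{6}
$$

### Dilations

Let $A_x=\frac12(x\cdot p+p\cdot x)$ and $A_X=\frac12(X\cdot P+P\cdot X)$. Thus $e^{itA_x}a(X,x)=e^{3t/2}a(X,e^tx)$, and similarly for $A_X$. A multiplier $S(p)$ has *order $d$* if $|\partial^\gamma S|\lesssim_\gamma\langle p\rangle^{d-|\gamma|}$ for all $\gamma$.

**Lemma 3.** *Let $S$ have order $0$, let $S'$ have order $-1$, and let $\theta\in C_c^\infty(\mathbb R^3)$. Then $r^{\mp1/2}Sr^{\pm1/2}$ are bounded on $L^2$, and*
$$
\|r^{1/2}[S,r^{-1}]r^{1/2}a\|+\|r^{-1/2}S'r^{1/2}\theta a\|\lesssim\|(A_x+i)^{-1}a\|.
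$$

*Proof.* We use two classical theorems.

- Stein [12]: if $M$ is bounded on $L^2(\mathbb R^3)$ and its kernel off the diagonal is $O(|x-x'|^{-3})$, then $r^bMr^{-b}$ is bounded for $|b|<3/2$.
- Calderón and Coifman–Meyer [3]: the commutator of a multiplier of order $1$ with a Lipschitz function is bounded on $L^2$.

Stein's theorem gives the first assertion. By the second theorem it also applies to $[Sp^l,r]$. Since $[S,r]p^l=[Sp^l,r]+iS\hat x^l$, the operator $r^{-1/2}[S,r]p^lr^{1/2}$ is bounded.

The operator $E=r^{1/2}[S,r^{-1}]r^{1/2}=-r^{-1/2}[S,r]r^{-1/2}$ is bounded by the first assertion. On the core $C_c^\infty(\mathbb R^3\setminus0)$ of $A_x$ we have
$$
r^{-1/2}A_x=\sum_lp^lr^{1/2}\hat x^l+c\,r^{-1/2}
$$
with a constant $c$. Hence $EA_x$ is bounded.

Likewise $r^{1/2}\theta A_x=\sum_lp^lr^{1/2}x^l\theta+r^{1/2}\tilde\theta$ with $\tilde\theta$ bounded, and $S'p^l$ has order $0$. Hence $r^{-1/2}S'r^{1/2}\theta(A_x+i)$ is bounded. ∎

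We write $k(\lambda)=\int\hat k(t)e^{it\lambda}dt$. The next lemma is a local form of transference [4].

**Lemma 4.** *Let $G\in\{A_x,A_X\}$, and let $k$ be a bounded function whose distributional Fourier transform is supported in $[-1,1]$. On Schwartz functions, $k(G)$ is bounded by $C\sup_{\mathbb R}|k|$ in each of the norms*
$$
\|a\|,\quad \|\langle X\rangle^{-1}a\|,\quad \|a\|_{-1/2},\quad \|a\|_{\mathcal W},\quad \|a\|_{\mathcal V}.
$$

*Proof.* Each is a Hilbert norm $|\cdot|$ in which $e^{itG}$ is uniformly bounded for $|t|\le3$. Take $\zeta\in C_c^\infty(-3,3)$ equal to $1$ near $[-2,2]$. For $|t'|\le1$,
$$
e^{it'G}k(G)a=\int\hat k(t)\,\zeta(t+t')e^{i(t+t')G}a\,dt.
$$
Plancherel's theorem in $t'$ gives $|k(G)a|^2\lesssim\int_{-1}^1|e^{it'G}k(G)a|^2dt'\lesssim\sup|k|^2\,|a|^2$. ∎

## 4. The main estimate and the proof of Theorem 1

Fix a smooth, real, radial function $\rho$ on $\mathbb R^3$ with $\rho(y)=1/|y|$ for $|y|\ge1$. Set
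$$
W=-\nu\big(\rho(x_1)+\rho(x_2)\big),\qquad \mathcal H=T+V+W,\qquad Q=\langle x_1\rangle^{-1}+\langle x_2\rangle^{-1},
$$
$$
\Omega=\{P:\ \tfrac12\le|P|\le2,\ \ P^l\ge|P|/3\ \text{ for } l=1,2,3\}.
$$
Note that $W\in S(|\nu|Q)$ and $\nabla W\in S(|\nu|Q^2)$. The interaction $V$ is not regularized.

**Proposition 5.** *There are constants $\varepsilon_1,C>0$ with the following property. Let $0\le\kappa\le\varepsilon_1$, $|\nu|\le\varepsilon_1$ and $\eta\in\mathbb R$. If $u\in L^2$ has $P$-spectrum in $\Omega$ and $(\mathcal H-i\eta)u=g$ with $Q^{-1}g\in L^2$, then*
$$
\|Qu\|\le C\|Q^{-1}g\|.
$$

By rotation invariance the same holds for every rotated copy of $\Omega$. The proposition is proved in Sections 5 and 6.

### Proof of Theorem 1 for one nucleus

Put the nucleus at the origin. Let $\eta\in\mathbb R$ and let $u\in L^2$ solve
$$
\big(T+V-\nu|x_1|^{-1}-\nu|x_2|^{-1}-i\eta\big)u=0.\tag{7}
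$$
We show that $u=0$. Choose $\omega\in C_c^\infty(\{\frac12<|P|<2\})$ with $\sum_{l\in\mathbb Z}\omega(2^{-l}P)=1$ for $P\ne0$. Put
$$
u_l=\omega(2^{-l}P)u,\qquad d_l=2^{l/2}\|Q(2^l\,\cdot)u_l\|.
$$

Write $\omega$ as a finite sum of smooth functions $\tilde\omega$, each supported in a rotated copy of $\Omega$. Since $P$ commutes with $T+V$,
$$
(\mathcal H-i\eta)\tilde\omega(P)u=-\nu(\mathcal C_1+\mathcal C_2)u,\qquad \mathcal C_j=\rho(x_j)\tilde\omega(P)-\tilde\omega(P)|x_j|^{-1}.
$$
The operators $\mathcal C_j$ are bounded by Hardy's inequality. At fixed $x$ we have $P=-i\nabla_y$ in the variable $y=x_j$. We claim that, in $L^2(\mathbb R^3_y)$,
$$
\|\langle y\rangle\mathcal C_ju_l\|\lesssim2^{l/2-|l|}\,\|\langle2^ly\rangle^{-1}u_l\|.\tag{8}
$$
We use the bound $\|\langle y\rangle\tilde\omega(P)a\|_{L^2}\lesssim\|\langle y\rangle a\|_{L^1}$.

For $|l|\le2$, write $\mathcal C_j=[\rho,\tilde\omega(P)]-\tilde\omega(P)(|y|^{-1}-\rho)$. The commutator is in $\Psi(\langle y\rangle^{-2})$, and $|y|^{-1}-\rho$ is in $L^2$ with compact support. This gives (8).

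For $|l|\ge3$ we have $\tilde\omega(P)u_l=0$, and only frequencies of $|y|^{-1}$ of size about $2^n$ contribute, where $n=\max(l,0)$. So we may replace $|y|^{-1}$ by $2^n\rho_1(2^ny)$, with $\rho_1$ a fixed Schwartz function. For $l\ge3$, Cauchy–Schwarz gives
$$
\|\langle y\rangle2^l\rho_1(2^ly)u_l\|_{L^1}\lesssim2^{-l/2}\|\langle2^ly\rangle^{-1}u_l\|.
$$
For $l\le-3$, the weighted Bernstein inequality gives
$$
\|\langle y\rangle\rho_1u_l\|_{L^1}\lesssim\|\langle2^ly\rangle^{-1}u_l\|_{L^\infty}\lesssim2^{3l/2}\|\langle2^ly\rangle^{-1}u_l\|.
$$
This proves (8).

Square (8) and integrate in $x$. Since $Q^{-1}\le\langle x_j\rangle$, Proposition 5 yields $d_0\le C|\nu|\sum_l2^{-|l|}d_l$. Rescaling (7) changes only $\eta$, on which $C$ does not depend. Hence
$$
d_k\le C|\nu|\sum_l2^{-|l-k|}d_l\qquad(k\in\mathbb Z).
$$
The number $d_*=\sup_k2^{-k/2}d_k$ is finite because $u\in L^2$. It satisfies $d_*\le C|\nu|\,d_*\sum_l2^{-|l|/2}$. For small $|\nu|$ this forces $d_*=0$, and so $u=0$.

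### Several nuclei

Take a smooth partition $\sum_{n=0}^N\vartheta_n^2=1$ on $\mathbb R^3$. Choose it so that $\vartheta_1,\dots,\vartheta_N$ are supported in disjoint closed balls around the nuclei and $\vartheta_0$ vanishes near the nuclei. Put $\Theta_{nn'}=\vartheta_n(x_1)\vartheta_{n'}(x_2)$. These functions preserve $D(H^*)$, and $\sum\Theta_{nn'}[T,\Theta_{nn'}]=0$. Therefore
$$
\langle u,H^*u\rangle=\sum_{n,n'}\langle\Theta_{nn'}u,H^*\Theta_{nn'}u\rangle\qquad(u\in D(H^*)).
$$

If $n=n'$ or $nn'=0$, then on the support of $\Theta_{nn'}$ the operator $H$ differs from a one-nucleus Hamiltonian by a bounded real function. Otherwise it differs by a bounded real function from a tensor sum of two one-particle Dirac–Coulomb operators. That sum is essentially self-adjoint for $\varepsilon_0<1/2$, by [8] and [11, Thm. VIII.33].

So every term on the right is real. Thus $H^*$ is symmetric, which proves Theorem 1. ∎

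## 5. Proof of Proposition 5: separated particles

### Preliminaries

It suffices to prove the estimate for Schwartz functions with $P$-spectrum in
$$
\Omega'=\{\tfrac13\le|P|\le3,\ \ P^l\ge|P|/4\ \text{ for } l=1,2,3\}.
$$
To see this, take spatial cutoffs $\zeta_n$ at radius $n$. The functions $Q^{-1}|\nabla\zeta_n|$ are uniformly bounded and their supports tend to infinity. Hence $Q^{-1}(\mathcal H-i\eta)\zeta_nu\to Q^{-1}g$ in $L^2$. By Theorem 2, each $\zeta_nu$ is a graph-norm limit of test functions with a common compact support. So there are test functions $u^{(n)}\to u$ with $Q^{-1}(\mathcal H-i\eta)u^{(n)}\to Q^{-1}g$. Finally apply $\psi(P)$, where $\psi$ is smooth, supported in $\Omega'$ and equal to $1$ on $\Omega$. Both convergences persist, because $Q^{-1}\psi(P)Q$ and $Q^{-1}[W,\psi(P)]$ are bounded.

From now on $u$ is such a Schwartz function. Implicit constants do not depend on $u,\kappa,\nu,\eta$. Put
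$$
D=|\nu|\,\|Qu\|^2+\|Qu\|\,\|Q^{-1}g\|+\|Q^{-1}g\|^2.
$$
We shall prove that, for small $\kappa$ and $|\nu|$,
$$
\|Qu\|^2\lesssim D.\tag{9}
$$
After decreasing $\varepsilon_1$, this implies the proposition.

Let $f=\mathcal Hu=g+i\eta u$. Since $|\eta|\|u\|^2\le|\langle u,g\rangle|$, we have $|\eta|\|u\|^2\le D$ and $|\eta|\|u\|\le\|g\|$. Consequently $\|f\|^2+\|Wu\|^2\lesssim D$, and
$$
|\langle a,f\rangle|\lesssim D\qquad\text{whenever }\ \|a\|\lesssim\|u\|\ \text{ and }\ \|Qa\|\lesssim\|Qu\|.\tag{10}
$$
We write $\tilde V=\kappa\rho(x)$. This function is smooth and equals $V$ for $r\ge1$.

### A half-space estimate

**Lemma 6.** *Let $\theta(x)$ be smooth, bounded with all its derivatives, and supported in $\{r\ge2\}$. Then $\|\langle x\rangle^{-1}\theta u\|_{\mathcal W}^2\lesssim_\theta D$.*

*Proof.* Let $y=x^1$, and let $p'$ denote the last two components of $p$. We use the Wiener–Hopf factor
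$$
\Lambda=(\langle p'\rangle-\partial_y)^{1/2},\qquad \Lambda^{-1}=\pi^{-1/2}\int_0^\infty t^{-1/2}e^{-t\langle p'\rangle}e^{t\partial_y}\,dt.
$$
Both $\Lambda^{-1}$ and $\Lambda=(\langle p'\rangle-\partial_y)\Lambda^{-1}$ are *one-sided*: the output on $\{y>1\}$ depends only on the input on $\{y>1\}$. Also $\Lambda^{\pm1}\in\Psi(\langle p\rangle^{\pm1/2})$, and the gradient of the symbol of $\Lambda^{-1}$ is in $S(\langle p\rangle^{-3/2})$.

Put
$$
w=\Lambda^{-1}u,\qquad F=(1-1/y)\mathbf 1_{y>1},\qquad I=\|y^{-1}\mathbf 1_{y>1}w\|^2.
$$
We have $i[2P\cdot p,F]=2P^1F'$, and $P^1\ge1/12$ on $\Omega'$. So (4) gives $I\lesssim|\operatorname{Im}\langle KFw,Tw\rangle|$. The function $KFw\in L^2$ vanishes for $y<1$. On $\{y>1\}$, one-sidedness gives
$$
Tw=\Lambda^{-1}f-(\tilde V+W)w-[\Lambda^{-1},W]u-[\Lambda^{-1},\tilde V]\Lambda w .
$$
We estimate the four contributions in order.

1. The bounded Lipschitz function $F$ is a bounded multiplier for $\|\cdot\|_{1/2}$ and commutes with $Q$. So (10) applies to $(\Lambda^{-1})^*KFw$. The contribution is $O(D)$.
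2. By (5) with $U=\tilde V+W$, the contribution is at most
$$
C\int_{y>1}\big(|\nabla U|+|U|y^{-2}\big)|w|^2\lesssim(\kappa+|\nu|)I+D.
$$
3. Since $K[\Lambda^{-1},W]\in\Psi(|\nu|Q^2)$, the contribution is $O(D)$.
4. The operator $E=K[\Lambda^{-1},\tilde V]\Lambda\in\Psi(\kappa\langle y\rangle^{-2})$ is one-sided. Hence $|\langle Fw,Ew\rangle|=|\langle Fw,E\mathbf 1_{y>1}w\rangle|\lesssim\kappa I$.

For small couplings it follows that $I\lesssim D$. If $\theta$ is supported in $\{y>1\}$, then $\theta u=\theta\Lambda\mathbf 1_{y>1}w$, and so
$$
\|\langle x\rangle^{-1}\theta u\|_{-1/2}^2\lesssim I\lesssim D.
$$
The same argument applies to all six half-spaces $\{\pm x^l>1\}$. On $\{r\ge2\}$ we have $\max_l|x^l|\ge2/\sqrt3>1$. A partition of unity therefore gives this bound for every $\theta$ in the statement.

The bound on $\|T_x\langle x\rangle^{-1}\theta u\|_{-1/2}$ now follows from the equation $T_xu=f-Wu-\tilde Vu-T_Xu$, valid for $r>1$. ∎

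Fix smooth radial cutoffs $\chi(x)$ and $\theta_0(x)$ as follows. The function $\chi$ equals $1$ for $r\le4$ and $0$ for $r\ge5$. The function $\theta_0$ equals $1$ for $3\le r\le6$ and is supported in $2<r<7$. Let
$$
s=[T,\chi]u=[T_x,\chi]\theta_0u.
$$
Since $s=\theta_0s$, Lemma 6 and (3) give
$$
\|s\|_{-1/2}\lesssim\sqrt D,\qquad |\langle a,s\rangle|\lesssim\sqrt D\,\|\theta_0a\|_{\mathcal W}\lesssim\sqrt D\,\|a\|_{\mathcal W}.\tag{11}
$$

### The exterior estimate

For $R\ge1$ let $\varphi_R(y)=(R^2+|y|^2)^{1/2}$ on $\mathbb R^3$. Its gradient is bounded and its higher derivatives are $O(\langle y\rangle^{-1})$, uniformly in $R$. Its Hessian and bi-Laplacian satisfy
$$
\varphi_R''\ge R^2\varphi_R^{-3},\qquad \Delta^2\varphi_R=-15R^4\varphi_R^{-7}\le0.\tag{12}
$$

**Lemma 7.** $\|Q(1-\chi)u\|^2\lesssim D$.

*Proof.* The function $a=(1-\chi)u$ solves $(T+\tilde V+W)a=(1-\chi)f-s$. By Lemma 6 and (11),
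$$
\|\langle x\rangle^{-1}a\|_{\mathcal W}+\|Ta\|_{-1/2}\lesssim\sqrt D.\tag{13}
$$
Let $\varphi=\int_1^\infty(\varphi_R-R)R^{-2}dR$. Then $\varphi''\gtrsim\langle y\rangle^{-2}$ and $\Delta^2\varphi\le0$. Put
$$
Y_j=\tfrac12\big(\nabla\varphi(x_j)\cdot p_j+p_j\cdot\nabla\varphi(x_j)\big),\qquad Y=\langle p\rangle^{-1}(Y_1-Y_2)\langle p\rangle^{-1}.
$$
Since $i[|p_j|^2,Y_j]=2p_j\cdot\varphi''(x_j)p_j-\frac12\Delta^2\varphi(x_j)$, identity (4) gives
$$
\sum_j\|\langle x_j\rangle^{-1}p_j\langle p\rangle^{-1}a\|^2\lesssim\operatorname{Im}\big\langle KYa,\ (1-\chi)f-s-Wa-\tilde Va\big\rangle.\tag{14}
$$

We have $Y\in\Psi(\langle p\rangle^{-1})$, with momentum gradient in $S(\langle p\rangle^{-2})$. Moreover $[K,Y]$ and $[T_x,Y]$ lie in $\Psi(Q\langle p\rangle^{-1})$. By (6), both $KY$ and $[T_x,KY]$ lie in $\Psi(1)$.

The term with $f$ is therefore $O(D)$ by (10). The term with $s$ is $O(D)$ by (11) and (13). For $U=W$ the operator in (5) lies in $\Psi(|\nu|Q^2)$. For $U=\tilde V$ it lies in
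$$
\Psi(\langle x\rangle^{-2}\langle p\rangle^{-1})+\Psi(Q\langle x\rangle^{-1}\langle p\rangle^{-1}).
$$
By (13), the right side of (14) is thus $\lesssim D+\sqrt D\,\|Qa\|$.

Finally, $|p_1|^2+|p_2|^2=2|p_1|^2-KT=2|p_2|^2+KT$, and this symbol is comparable to $\langle p\rangle^2$ for $P\in\Omega'$. Inverting it gives
$$
\|\langle x_j\rangle^{-1}a\|\lesssim\|\langle x_j\rangle^{-1}p_j\langle p\rangle^{-1}a\|+\|Ta\|_{-1}.
$$
Hence $\|Qa\|^2\lesssim D+\sqrt D\,\|Qa\|$, which proves the lemma. ∎

## 6. Proof of Proposition 5: the collision region

Let $v=\chi u$. It solves
$$
\mathcal Hv=f_0:=\chi f+s.
$$
Where $r$ is bounded, $Q$ is comparable to $\langle X\rangle^{-1}$. It therefore remains to prove $\|\langle X\rangle^{-1}v\|^2\lesssim D$.

### Localization in a dilation generator

Let $\mathcal K$ be the space of functions $k$ with $\hat k\in C_c^\infty([-1,1])$. Elements of $\mathcal K$ that depend on parameters will always range over bounded subsets of this space.

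Fix $h$ with $\hat h\in C_c^\infty(-\frac12,\frac12)$ even and nonnegative, normalized by $\int h^2=1$. Then $h(0)>0$, and Poisson summation gives $\sum_{n\in\mathbb Z}h(\lambda-n)^2=1$.

For $G\in\{A_x,A_X\}$ and $R\ge10$, put
$$
\mathcal S=\sup_{n\in\mathbb Z}\|h(G/R-n)v\|_{\mathcal V}^2.
$$
This is finite by Lemma 4. All constants below are independent of $R$ and $n$. For $k\in\mathcal K$ we have
$$
\|k(G/R-n)v\|_{\mathcal V}^2\lesssim\mathcal S.\tag{15}
$$
Indeed, insert $\sum_{n'}h(G/R-n')^2=1$ and apply Lemma 4, using $\sup|k(\cdot-n)h(\cdot-n')|\lesssim\langle n-n'\rangle^{-2}$.

Let $v_t=e^{itG}v$ for $|t|\le1/10$. Then
$$
\mathcal Hv_t=b(t)e^{itG}f_0+c(t)H_xv_t+e_t,\qquad \|\langle X\rangle e_t\|\lesssim|t\nu|\,\|Qu\|,\tag{16}
$$
where
$$
(b,c)=(1,\,1-e^{-t})\ \text{ for }G=A_x,\qquad (b,c)=(e^t,\,1-e^t)\ \text{ for }G=A_X.
$$
To verify (16), note that $H_x$ is homogeneous of degree $-1$ in $x$ and commutes with $A_X$. Similarly, $T_X$ is homogeneous of degree $-1$ in $X$ and commutes with $A_x$. The error $e_t$ comes from $W$, which satisfies, for $r\le5$,
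$$
|W(X,e^{-t}x)-W(X,x)|+|W(e^{-t}X,x)-e^tW(X,x)|\lesssim|t\nu|\langle X\rangle^{-2}.
$$
The second bound uses the exact Coulomb tail of $\rho$.

Now fix $n$ and set
$$
w=h(G/R-n)v=\int\hat h(\tau)e^{-in\tau}v_{\tau/R}\,d\tau.
$$
This is a Schwartz function supported in $r\le6$. Its $P$-spectrum lies in a fixed compact set on which $P^1\gtrsim1$. Also $\|w\|\lesssim\|u\|$ and $\|Qw\|\lesssim\|Qu\|$. Integrating (16) gives
$$
\mathcal Hw=k_1(G/R-n)f_0+R^{-1}H_xk_2(G/R-n)v+e,\tag{17}
$$
with $k_1,k_2\in\mathcal K$ and $\|\langle X\rangle e\|\lesssim|\nu|\|Qu\|$.

**Lemma 8.** $|\langle w,H_xw\rangle|\lesssim RD$.

*Proof.* Let $\Phi(t)=\langle v,H_xv_t\rangle$. Pair (16) with $v$ and use the symmetry of $\mathcal H$:
$$
c(t)\Phi(t)=\langle f_0,v_t\rangle-b(t)\langle v_{-t},f_0\rangle+O(|t|D).\tag{18}
$$
By homogeneity, $\langle v_{t'},H_xv_t\rangle$ equals $e^{t'}\Phi(t-t')$ for $G=A_x$ and $\Phi(t-t')$ for $G=A_X$. Hence
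$$
\langle w,H_xw\rangle=\int\gamma(\tau)e^{-in\tau}\Phi(\tau/R)\,d\tau,
$$
where $\gamma$ ranges over a bounded subset of $C_c^\infty([-1,1])$.

Insert (18). Since $t/c(t)$ is smooth, we obtain
$$
\langle w,H_xw\rangle=R\langle f_0,k_+(G)v\rangle+R\langle k_-(G)v,f_0\rangle+O(D),
$$
$$
k_\pm(\lambda)=\mathrm{p.v.}\int\gamma_\pm(\tau)e^{\pm i\tau(\lambda/R-n)}\frac{d\tau}{\tau},
$$
with $\gamma_\pm$ of the same type as $\gamma$. The functions $k_\pm$ are uniformly bounded and have Fourier support in $[-1/R,1/R]$.

The part $\chi f$ of $f_0$ contributes $O(RD)$ by Lemma 4 and (10). On the support of $s$, where $4\le r\le5$, we have $k_\pm(G)v=k_\pm(G)\theta_0v$ because $R\ge10$. By (11), Lemma 4 and Lemma 6, the part $s$ contributes at most $CR\sqrt D\,\|\theta_0v\|_{\mathcal W}\lesssim RD$. ∎

### Two multipliers

We test (17) with
$$
Y^{\rm rel}=\langle p\rangle^{-1/2}x^1\langle p\rangle^{-1/2},\qquad Y^{\rm cm}=\nabla\varphi_R(X)\cdot p\,\langle p\rangle^{-2}.
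$$
Fix $\theta_1\in C_c^\infty(\mathbb R^3_x)$ equal to $1$ for $r\le7$, so that $w=\theta_1w$.

For either choice of $Y$, the operator $M=KY\theta_1$ satisfies $M,[T_x,M]\in\Psi(1)$ by (6). With the cutoff in $P$ understood, $M$ is also a finite sum of products of three factors: a bounded operator in $X$, a multiplier of order $0$ in $p$, and a bounded function of $x$. Together with Lemma 3, this shows that $M$ is bounded in the norms $\|\cdot\|$, $\|\langle X\rangle^{-1}\cdot\|$ and $\|\cdot\|_{\mathcal V}$.

Pair (17) with $Mw$. For the first term use Lemma 4, (10) and (11). For the second use (3) and (15). The third is $O(D)$. The result is
$$
|\langle KYw,\mathcal Hw\rangle|\lesssim D+\sqrt{D\mathcal S}+\mathcal S/R.
$$
In (5) with $U=W$, the first two terms contribute $O(D)$. Since $[K,Y]\in\Psi(\langle p\rangle^{-1})$, the third contributes at most $C\|Ww\|\|w\|_{-1}\lesssim\sqrt{D\mathcal S}$. Thus (4) gives, for both multipliers,
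$$
\langle w,i[2P\cdot p,Y]w\rangle\lesssim D+\sqrt{D\mathcal S}+\mathcal S/R+|\operatorname{Im}\langle KYw,Vw\rangle|.\tag{19}
$$

**Lemma 9.** *There is $R_0$ such that, for sufficiently small couplings, $\mathcal S\lesssim RD$ for all $R\ge R_0$ and both choices of $G$.*

*Proof.* Take $Y=Y^{\rm rel}$. Then $i[2P\cdot p,Y]=2P^1\langle p\rangle^{-1}$, so the left side of (19) controls $\|w\|_{-1/2}^2$.

Write $KY=x^1S+M'$, where $S=(\alpha_1+\alpha_2)\cdot p\,\langle p\rangle^{-1}$ and $M'\theta_1\in\Psi(\langle p\rangle^{-1})$. By (3),
$$
|\langle M'w,Vw\rangle|\le\|M'w\|_{1/2}\|Vw\|_{-1/2}\lesssim\sqrt\kappa\,\mathcal S.
$$

The remaining term is $\kappa\operatorname{Im}\langle Sw,\hat x^1w\rangle$. Given $\delta\in(0,1)$, use a smooth cutoff to split $\hat x^1$ into a smooth part and a part supported in $r\le\delta$. The commutator of the smooth part with $S$ lies in $\Psi(\langle p\rangle^{-1})$, so that part contributes at most $C_\delta\kappa\mathcal S$. For the other part, $\kappa\mathbf 1_{r\le\delta}\le\delta V$ and Lemma 3 give the bound
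$$
\delta\,\|V^{1/2}Sw\|\,\|V^{1/2}w\|\lesssim\delta\mathcal S.
$$
Therefore
$$
\|w\|_{-1/2}^2\lesssim D+\sqrt{D\mathcal S}+\big(R^{-1}+\delta+C_\delta\sqrt\kappa\big)\mathcal S.
$$

Next write $T_xw=\mathcal Hw-T_Xw-Vw-Ww$. By (17), (3), (11) and (15),
$$
\|T_xw\|_{-1/2}^2\lesssim\|w\|_{-1/2}^2+D+(\kappa+R^{-2})\mathcal S.
$$
Finally, because $V\ge0$, Lemma 8 and (3) give
$$
\|V^{1/2}w\|^2=\langle w,H_xw\rangle-\langle w,T_xw\rangle\lesssim RD+\|w\|_{\mathcal W}^2.
$$
Combine the last three bounds and take the supremum over $n$:
$$
\mathcal S\lesssim RD+\sqrt{D\mathcal S}+\big(R^{-1}+\delta+C_\delta\sqrt\kappa\big)\mathcal S.
$$
Choose $\delta$ small and $R_0$ large, and then $\kappa$ small. Since $\mathcal S$ is finite, the terms containing it can be absorbed. ∎

### End of the proof

We use Lemma 9 once for each generator.

First take $G=A_x$ and $R=R_0$. We have $e^{itA_x}V^{1/2}=e^{-t/2}V^{1/2}e^{itA_x}$. So (15) and Lemma 9 give
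$$
\|k(A_x/R_0-n)V^{1/2}v\|^2\lesssim D\qquad(k\in\mathcal K,\ n\in\mathbb Z).
$$
Apply this with $k(\lambda)=(\lambda+i)h(\lambda)$, and use $|\lambda+i|^{-1}\lesssim\langle n\rangle^{-1}|\lambda/R_0-n+i|$. We obtain
$$
\|(A_x+i)^{-1}V^{1/2}v\|^2=\sum_n\|(A_x+i)^{-1}h(A_x/R_0-n)V^{1/2}v\|^2\lesssim\sum_n\langle n\rangle^{-2}D\lesssim D.\tag{20}
$$

Now take $G=A_X$, $R\ge R_0$, $w=h(A_X/R)v$ and $Y=Y^{\rm cm}$. Put $a=V^{1/2}w$. The bounded operator $h(A_X/R)$ commutes with $A_x$ and $V$. Hence Lemma 9 and (20) give
$$
\|a\|^2\lesssim RD,\qquad \|(A_x+i)^{-1}a\|^2\lesssim D.
$$

Write
$$
KY=\sum_l\partial_l\varphi_R(X)\,S_l+\tfrac12\sum_l\big((\alpha_1-\alpha_2)\cdot P\big)\,\partial_l\varphi_R(X)\,S_l',
$$
where $S_l'=p^l\langle p\rangle^{-2}$ has order $-1$, and $S_l=\big((\alpha_1+\alpha_2)\cdot p\big)S_l'$ is self-adjoint of order $0$. In $\operatorname{Im}\langle KYw,Vw\rangle$, the first sum enters only through the commutators $[S_l,V]$. Lemma 3 therefore gives
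$$
\begin{aligned}
|\operatorname{Im}\langle KYw,Vw\rangle|&\lesssim\|a\|\sum_l\Big(\|r^{1/2}[S_l,r^{-1}]r^{1/2}a\|+\|r^{-1/2}S_l'r^{1/2}\theta_1a\|\Big)\\
&\lesssim\|a\|\,\|(A_x+i)^{-1}a\|\lesssim\sqrt R\,D.
\end{aligned}
$$
By Lemma 9, the whole right side of (19) is $O(\sqrt R\,D)$. On the left side, (12) gives
$$
i[2P\cdot p,Y]=2\,\big(p\cdot\varphi_R''(X)p\big)\langle p\rangle^{-2}\gtrsim R^{-1}\mathbf 1_{|X|\le R}\big(1-\langle p\rangle^{-2}\big).
$$
Since $\|w\|_{-1}^2\lesssim RD$, we conclude that
$$
\|\mathbf 1_{|X|\le R}\,h(A_X/R)v\|^2\lesssim R^{3/2}D.\tag{21}
$$

It remains to remove the factor $h(A_X/R)$. We have
$$
h(A_X/R)v-h(0)v=\frac iR\int\hat h(\tau)\int_0^\tau e^{i\tau'A_X/R}A_Xv\,d\tau'\,d\tau .
$$
Let $t\ge1$ and $R=Lt$, where $L\ge R_0$. This formula and (21) give
$$
\|\mathbf 1_{|X|\le t}v\|^2\lesssim(Lt)^{3/2}D+L^{-2}\big(\|\mathbf 1_{|X|\le2t}Pv\|^2+\|\mathbf 1_{|X|\le2t}v\|^2\big).
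$$
Multiply by $t^{-2}$ and sum over $t=1,2,4,\dots$. The series $\sum t^{-1/2}$ converges, and $\sum t^{-2}\mathbf 1_{|X|\le t}$ is comparable to $\langle X\rangle^{-2}$. Also $\|\langle X\rangle^{-1}Pv\|\lesssim\|\langle X\rangle^{-1}v\|$, because $v$ has $P$-spectrum in $\Omega'$. Hence
$$
\|\langle X\rangle^{-1}v\|^2\lesssim L^{3/2}D+L^{-2}\|\langle X\rangle^{-1}v\|^2.
$$
Fixing $L$ large gives $\|Qv\|^2\lesssim D$. Together with Lemma 7 this is (9). Proposition 5, and with it Theorem 1, is proved. ∎
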